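\documentclass[reqno,12pt]{amsart}
\usepackage{amsmath,amsthm,amssymb}

\theoremstyle{plain}
\newtheorem{thm}{Theorem}[section]
\newtheorem{lem}[thm]{Lemma}
\newtheorem{prop}[thm]{Proposition}
\theoremstyle{definition}
\newtheorem{defn}[thm]{Definition}
\theoremstyle{remark}
\newtheorem{rmk}[thm]{Remark}
\numberwithin{equation}{section}

\def\CC{{\mathbb C}}
\def\HH{{\mathbb H}}
\def\QQ{{\mathbb Q}}
\def\RR{{\mathbb R}}
\def\ZZ{{\mathbb Z}}
\def\ve{\varepsilon}
\DeclareMathOperator{\mult}{mult}
\DeclareMathOperator{\Lie}{Lie}
\DeclareMathOperator{\dist}{dist}

\begin{document}
\title[Multiplicities of theta functions]{Multiplicities of theta functions and minimal weights of Jacobi forms}
\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{abstract}
The asymptotic maximal order of vanishing of theta functions at a point is determined, up to an absolute constant factor, for all polarized complex abelian varieties. For simple abelian varieties, the multiplicity bound of Koll\'ar and Ein--Lazarsfeld is extended to polarizations of arbitrary degree. An application to the minimal weight of weak Jacobi forms of lattice index is given.
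\end{abstract}
\maketitle

\section{Introduction}

Let $(A,L)$ be a polarized complex abelian variety of dimension $g$ and degree $\chi=(L^g)/g!$. We study the supremum $\mu(A)$ of the multiplicities at a point of the effective $\QQ$-divisors numerically equivalent to $L$.

For a principal polarization, the bound $\mu(A)\le g$ is due to Koll\'ar \cite{Kollar} (for the theta divisor) and Ein--Lazarsfeld \cite{EL}. Extensions to other polarizations, mainly on simple abelian varieties, are obtained in Debarre--Hacon \cite{DH} and Pareschi \cite{Pareschi}, under the assumption that $\chi$ is small in terms of $g$. For arbitrary $\chi$, one has the zero estimates of Philippon \cite{Philippon} and Nakamaye \cite{Nakamaye}. For a simple abelian variety their method gives an upper bound of order $g^2\chi^{1/g}$, whereas counting parameters gives the lower bound $g\chi^{1/g}/e$. To our knowledge, this gap of order $g$ has remained open.

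In this paper the gap is closed for all polarized abelian varieties. We attach to $(A,L)$ a number $\sigma(A)$, which depends only on the degrees of the abelian subvarieties, and prove
$$
\sigma(A)/e\le\mu(A)\le4\sigma(A).
$$
For a simple abelian variety we have $\sigma(A)=g\chi^{1/g}$, and we prove $\mu(A)\le g\chi^{1/g}$.

The minimal weight of weak Jacobi forms is known in rank one \cite{EZ}, in rank two \cite{WW}, and for the Weyl invariant forms of root lattices \cite{Wirth,Sakai}. For general lattices, bounds for the vanishing order at the cusp \cite{LW} and a formula for the sum of the weights of generators \cite{LWZ} are known. We deduce that the minimal weight is also governed by $\sigma$.

The paper is arranged in the following way. Section 2 introduces the invariants $\sigma$ and $\mu$ and the weak Jacobi forms. The main theorem (Theorem \ref{main}) is stated in Section 3.

Its proof occupies Section 4. There we assign a ``width'' to every subvariety through the origin. The width is subadditive for sums of subvarieties, and the product of the smallest widths in dimensions $1,\dots,g$ is at most $(L^g)$. The second property is a form of the inequality for successive minima of Ambro--Ito \cite{AI}. Sums of a curve are used already in \cite{Nakamaye}. The factor $g$ is gained by using sums of subvarieties of every dimension.

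The facts on dimensions of such sums which are needed for this purpose are proved in Section 5. Jacobi forms are treated in Section 6. Appendix A contains two numerical lemmas.

\section{Polarized abelian varieties and Jacobi forms}

\subsection{Abelian subvarieties and quotients}

We first fix the notation (cf. \cite{BL}). Let $A$ be a complex abelian variety of dimension $g\ge1$. By a polarization we mean an ample class $L\in NS(A)\otimes\QQ$. We identify it with a positive definite Hermitian form on $\Lie A$ whose imaginary part is rational on the period lattice. Put
$$
\chi(A):=(L^g)/g!,\qquad d(A):=\chi(A)^{1/g}.
$$
The number $\chi(A)$ is the covolume of the period lattice for the real part of $L$.

An abelian subvariety $B\subset A$ is polarized by restriction. The orthogonal complement of $\Lie B$ is the Lie algebra of an abelian subvariety $B^\perp$, and $p:B^\perp\to A/B$ is an isogeny. We polarize $A/B$ by the class $L_{A/B}$ with $p^*L_{A/B}=L|_{B^\perp}$. These operations are transitive, and the description by covolumes gives
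\begin{equation}\label{chi}
\chi(A)=\chi(B)\chi(A/B),
\end{equation}
where $\chi(0):=1$. Subquotients of $A$ will carry these polarizations unless another one is named.

\subsection{The canonical filtration}\label{filt}

We call $A$ semistable if $d(B)\ge d(A)$ for all abelian subvarieties $B\ne0$. By (\ref{chi}), this means that $d(A/B)\le d(A)$ for all $B\neq A$.

A lattice has only finitely many sublattices of bounded covolume, so $d(B)$ attains a minimum. Let $B_1$ be a minimizer of the largest dimension, and repeat the construction in $A/B_1$. We obtain
$$
0=B_0\subset B_1\subset\cdots\subset B_r=A,
$$
where each $B_i/B_{i-1}$ is semistable and the numbers $d_i:=d(B_i/B_{i-1})$ satisfy $d_1<\cdots<d_r$. This is the analogue of the canonical filtration of Stuhler \cite{Stuhler} and Grayson \cite{Grayson}, and it is unique by their argument.

\begin{defn}
With $g_i:=\dim B_i/B_{i-1}$, we put $\sigma(A):=\sum_{i=1}^rg_id_i$.
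\end{defn}

\subsection{Multiplicities}

For an effective $\QQ$-divisor $D$ and an irreducible subvariety $V\subset A$, let $\mult_VD$ be the multiplicity of $D$ at a general point of $V$. It is the minimum of $\mult_xD$ over $x\in V$.

\begin{defn}
We put
$$
\mu(A):=\sup\{\mult_0D\mid D\text{ is an effective $\QQ$-divisor},\ D\equiv L\},
$$
and $\mu(0):=0$.
\end{defn}

This number is finite, as one sees by intersecting $D$ with a general complete intersection curve through $0$. Since translation preserves numerical classes, any other point gives the same supremum.

For sufficiently divisible $m$, a line bundle of class $mL$ has $m^g\chi(A)$ independent sections. Vanishing to order $s$ at $0$ imposes at most $\binom{s+g-1}{g}$ conditions. Hence
\begin{equation}\label{count}
\mu(A)\ge(g!\,\chi(A))^{1/g}\ge g\,d(A)/e.
\end{equation}

\subsection{Lattices and weak Jacobi forms}

For a Euclidean lattice $\Lambda$ of rank $n\geq 1$, let $\det\Lambda$ be its Gram determinant and $\Lambda^*$ its dual. Let $\Lambda(t)$ be $\Lambda$ with the inner product multiplied by $t$. We define $\sigma(\Lambda)$ as in Section \ref{filt}, with primitive sublattices, rank and $\det$ in place of abelian subvarieties, dimension and $\chi$. Then $\sigma(\Lambda(t))=t\sigma(\Lambda)$.

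Let $\Lambda$ be even, and let $\HH$ be the upper half plane. A weak Jacobi form of weight $k\in\ZZ$ and index $\Lambda$ is a holomorphic function
$$
\phi(\tau,z)=\sum_{m\in\ZZ_{\ge0}}\sum_{\ell\in\Lambda^*}c(m,\ell)e^{2\pi i(m\tau+(\ell,z))}
$$
on $\HH\times(\Lambda\otimes\CC)$ such that
\begin{align*}
\phi\Big(\frac{a\tau+b}{c\tau+d},\frac{z}{c\tau+d}\Big)&=(c\tau+d)^ke^{\pi ic(z,z)/(c\tau+d)}\phi(\tau,z),\\
\phi(\tau,z+x\tau+y)&=e^{-\pi i((x,x)\tau+2(x,z))}\phi(\tau,z)
\end{align*}
for $\left(\begin{smallmatrix}a&b\\c&d\end{smallmatrix}\right)\in SL_2(\ZZ)$ and $x,y\in\Lambda$. We write $k_{\min}(\Lambda)$ for the least weight of a non-zero weak Jacobi form of index $\Lambda$.

\section{Main theorem}

\begin{thm}\label{main}
Let $(A,L)$ be a polarized complex abelian variety of dimension $g$, and let $\Lambda$ be a positive definite even lattice of rank $n$.
\begin{enumerate}
\item[(i)] We have
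$$
\frac1e\,\sigma(A)\le\mu(A)\le4\,\sigma(A).
$$
\item[(ii)] If $A$ is simple, then $\mu(A)\le g\,\chi(A)^{1/g}$.
\item[(iii)] We have
$$
-4\,\sigma(\Lambda)\le k_{\min}(\Lambda)\le-\frac{3}{\pi e}\,\sigma(\Lambda)+7n.
$$
\end{enumerate}
\end{thm}

\begin{rmk}
A principally polarized product of elliptic curves has $\mu=\sigma=g$. So the constant $4$ in (i) cannot be replaced by a number less than $1$. We expect that $\mu\le\sigma$ always holds, but this is proved here only for simple $A$.

The Jacobian of a very general hyperelliptic curve is simple, and its theta divisor has a point of multiplicity $\lfloor(g+1)/2\rfloor$. Hence (ii) is optimal up to a factor $2$.

The papers \cite{Kollar,EL,DH,Pareschi} also bound log canonical thresholds. We treat only multiplicities.
\end{rmk}

\section{Proof of main theorem}

Throughout this section, $D$ runs over the effective $\QQ$-divisors with $D\equiv L$, and $V,W$ are irreducible closed subvarieties of $A$ containing $0$.

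\subsection{The width of a subvariety}

\begin{defn}
The width of $V$ is
$$
\|V\|:=\sup_D\,(\mult_0D-\mult_VD).
$$
For $1\le k\le g$ we put $\ve_k:=\inf\{\|V\|\mid\dim V=k\}$.
\end{defn}

We have $\ve_g=\|A\|=\mu(A)$. If $V\subset W$, then $0\le\|V\|\le\|W\|$. It follows that $\ve_1\le\cdots\le\ve_g$.

\begin{prop}\label{subadd}
We have $\|V+W\|\le\|V\|+\|W\|$.
\end{prop}

\begin{proof}
Fix $D$ and take a general point $(v,w)\in V\times W$. Then $\mult_vD=\mult_VD$ and $\mult_{v+w}D=\mult_{V+W}D$. By definition, $\mult_0D-\mult_vD\le\|V\|$. Applying the definition to the translate of $D$ by $-v$, we get
$$
\mult_vD-\mult_{v+w}D\le\mult_vD-\mult_{v+W}D\le\|W\|.
$$
The sum of these two inequalities is the assertion.
\end{proof}

The next lemma is the usual differentiation argument of zero estimates.

\begin{lem}\label{diff}
Let $m$ be a positive integer such that $mD$ is integral, and put $a:=m(\mult_0D-\mult_VD)$. Then $\mathcal O_A(mD)|_V$ has a non-zero section whose germ at $0$ lies in the $a$-th power of the maximal ideal of $\mathcal O_{V,0}$.
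\end{lem}

\begin{proof}
Put $\nu:=m\mult_VD$, and let $f_\alpha$ be local equations of $mD$. All derivatives of $f_\alpha$ of order less than $\nu$ vanish on $V$. There is a product $\partial$ of $\nu$ translation invariant vector fields such that $\partial f_\alpha$ does not vanish identically on $V$. If $f_\alpha=u_{\alpha\beta}f_\beta$, the Leibniz rule gives $\partial f_\alpha=u_{\alpha\beta}\,\partial f_\beta$ on $V$. So the functions $\partial f_\alpha|_V$ define a non-zero section. The order of $\partial f_\alpha$ at $0$ is at least $m\mult_0D-\nu=a$.
\end{proof}

\begin{prop}[cf. \cite{AI}]\label{bezout}
We have $\ve_1\cdots\ve_g\le g!\,\chi(A)$.
\end{prop}

\begin{proof}
We show by induction on $k=\dim V$ that
\begin{equation}\label{deg}
(L^k\cdot V)\ge\ve_1\cdots\ve_k\,\mult_0V.
\end{equation}
The case $k=0$ is trivial. For $k\ge1$, take $D$, $m$, $a$ and the section of Lemma \ref{diff}. Let $\sum n_iZ_i$ be its cycle of zeros. By the local inequality for multiplicities of proper intersections \cite[\S12.4]{Fulton}, we have
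$$
\sum_in_i\mult_0Z_i\ge a\,\mult_0V,
$$
where $\mult_0Z_i=0$ if $0\notin Z_i$. Since $L$ is ample, the induction hypothesis gives
$$
m(L^k\cdot V)=\sum_in_i(L^{k-1}\cdot Z_i)\ge\ve_1\cdots\ve_{k-1}\,a\,\mult_0V.
$$
The supremum of $a/m$ over all $D$ is $\|V\|\ge\ve_k$. This proves (\ref{deg}), and the case $V=A$ is the proposition.
\end{proof}

\subsection{Widths of abelian subvarieties}

This subsection prepares the induction on $g$.

\begin{prop}\label{quot}
For an abelian subvariety $B\subset A$, we have
$$
\mu(A)\le\|B\|+\mu(A/B),\qquad\|B\|\le\mu(B).
$$
\end{prop}

\begin{proof}
The second inequality follows from Lemma \ref{diff} with $V=B$. For the first, it is enough to show that $\nu:=\mult_BD$ is at most $\mu(A/B)$. We may assume $B\ne A$.

Since $B+B^\perp=A$, we can translate $D$ by a point of $B$ so that its support does not contain $B^\perp$. This does not change $\nu$. Then $D|_{B^\perp}$ has multiplicity at least $\nu$ at every point of $B\cap B^\perp$, the kernel of $p:B^\perp\to A/B$. The average of its translates by this kernel is $p^*D'$ for an effective $\QQ$-divisor $D'\equiv L_{A/B}$. As $p$ is \'etale, $\mult_0D'\ge\nu$.
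\end{proof}

The following proposition is the main step.

\begin{prop}\label{key}
There is an abelian subvariety $B\ne0$, possibly $A$ itself, such that
$$
\|B\|\le4\,d(A)\dim B.
$$
\end{prop}

\begin{proof}
Let $\lambda$ be the infimum of $\|B\|/\dim B$ over the abelian subvarieties $B\ne0$. We show $\lambda<4d(A)$, and we may assume $\lambda>0$.

Let $\dim V=k\ge1$. For $q\ge1$, let $qV$ be the sum of $q$ copies of $V$, and let $G_q$ be the identity component of its stabilizer. Since $0\in qV$, we have $G_q\subset qV$. Proposition \ref{subadd} gives
$$
\lambda\dim G_q\le\|G_q\|\le\|qV\|\le q\|V\|.
$$
Put $y:=\|V\|/(\lambda g)$. Then $\dim G_q\le g\min(1,qy)$, and Proposition \ref{sums} yields
$$
\frac kg\le\sum_{q\ge2}\frac{\min(1,qy)}{q(q-1)}.
$$
By Lemma \ref{A1} (i), this implies $\|V\|\ge\lambda k/u(k/g)$, where $u$ is the function defined there. So $\ve_k\ge\lambda k/u(k/g)$. From Proposition \ref{bezout} and Lemma \ref{A1} (ii) we obtain
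$$
g!\,\chi(A)\ge\frac{g!\,\lambda^g}{\prod_{k=1}^gu(k/g)}>g!\,(\lambda/4)^g.\qedhere
$$
\end{proof}

\subsection{Proof of main theorem}

The parts of Theorem \ref{main} are proved separately in Propositions \ref{upper}, \ref{lower}, \ref{simple}, \ref{Jlow} and \ref{Jup}.

\begin{prop}\label{upper}
We have $\mu(A)\le4\sigma(A)$.
\end{prop}

\begin{proof}
We first claim that $\mu(A)\le4g\delta$ whenever all non-zero quotients $A'$ of $A$, including $A$, satisfy $d(A')\le\delta$. Take $B$ as in Proposition \ref{key}. The hypothesis passes to $A/B$. By Proposition \ref{quot} and induction on $g$,
$$
\mu(A)\le4\delta\dim B+4\delta(g-\dim B)=4g\delta.
$$
The claim applies to the semistable pieces of the canonical filtration and gives $\mu(B_i/B_{i-1})\le4g_id_i$. Finally, Proposition \ref{quot} shows that $\mu(A)\le\sum_i\mu(B_i/B_{i-1})$.
\end{proof}

\begin{prop}\label{lower}
We have $\mu(A)\ge\sigma(A)/e$.
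\end{prop}

\begin{proof}
The space $\Lie A$ is the orthogonal sum of the spaces $\Lie B_j\cap(\Lie B_{j-1})^\perp$, which are Lie algebras of abelian subvarieties. Accordingly $L=L_1+\cdots+L_r$, with rational semipositive classes $L_j$ supported on these summands.

Choose rational numbers $0=t_0<t_1<\cdots<t_r$ with $t_j\le d_j$, and put
$$
M_i:=\sum_{j\ge i}t_j^{-1}L_j,\qquad N_i:=\sum_{j\ge i}g_j.
$$
Then
\begin{equation}\label{decomp}
L=\sum_{i=1}^r(t_i-t_{i-1})M_i.
\end{equation}
The class $M_i$ is the pull-back of a polarization of $A/B_{i-1}$ of degree $\prod_{j\ge i}(d_j/t_j)^{g_j}\ge1$. Pull-back by a smooth morphism preserves multiplicities. So by (\ref{count}), the supremum of the multiplicities at $0$ of effective $\QQ$-divisors of class $M_i$ is at least $N_i/e$. Combining such divisors by (\ref{decomp}), we get
$$
\mu(A)\ge\frac1e\sum_i(t_i-t_{i-1})N_i=\frac1e\sum_jg_jt_j.
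$$
Now let $t_j$ tend to $d_j$.
\end{proof}

\begin{prop}\label{simple}
If $A$ is simple, then $\mu(A)\le g\,d(A)$.
\end{prop}

\begin{proof}
Let $\dim V=i$ and $\dim W=j$, with $i,j\geq1$ and $i+j\le g$. Since $A$ is simple, either $V+W=A$ or $V+W$ has finite stabilizer. In the first case $g\le i+j$, so $\dim(V+W)=i+j$. In the second case the same equality holds by Lemma \ref{kneser}.

Proposition \ref{subadd} therefore gives $\ve_{i+j}\le\ve_i+\ve_j$. Also $\ve_g=\mu(A)>0$. By Lemma \ref{A2} and Proposition \ref{bezout},
$$
g!\,(\mu(A)/g)^g\le\ve_1\cdots\ve_g\le g!\,\chi(A).\qedhere
$$
\end{proof}

\begin{proof}[Proof of Theorem \ref{main}]
Propositions \ref{upper} and \ref{lower} give (i), and Proposition \ref{simple} is (ii). Part (iii) is derived from (i) in Propositions \ref{Jlow} and \ref{Jup}.
\end{proof}

\section{Sums of subvarieties}

No polarization is used in this section. We begin with an analogue of Kneser's theorem on sumsets, which goes back to Debarre \cite{Debarre}, and include its proof.

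\begin{lem}\label{kneser}
Let $V,W\subset A$ be irreducible subvarieties. If $X:=V+W$ has finite stabilizer, then $\dim X=\dim V+\dim W$.
\end{lem}

\begin{proof}
We regard all tangent spaces as subspaces of $\Lie A$. Suppose that $\dim X<\dim V+\dim W$, and let $x$ be a smooth point of $X$. The fiber of $V\times W\to X$ over $x$ has positive dimension, so $V\cap(x-W)$ contains an irreducible curve $C$. For $v\in C$, the curve $C+(x-v)$ lies in $X$. Hence $T_vC\subset T_xX$ for all smooth points $v$ of $C$.

Let $B_x\ne0$ be the abelian subvariety generated by $C-C$. A sum of sufficiently many copies of $C$ is a translate of $B_x$. By generic smoothness, the lines $T_vC$ span $\Lie B_x$. Thus $\Lie B_x\subset T_xX$.

There are only countably many abelian subvarieties $B$, and for each of them the condition $\Lie B\subset T_xX$ is closed on the smooth locus of $X$. So one $B\ne0$ satisfies it on the whole smooth locus. Then the vector fields in $\Lie B$ are tangent to $X$, and $B$ stabilizes $X$. This is a contradiction.
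\end{proof}

\begin{prop}\label{sums}
Let $V\subset A$ be an irreducible subvariety. Let $G_q$ be the identity component of the stabilizer of $qV=V+\cdots+V$ $(q$ terms$)$. Then
$$
\dim V\le\sum_{q\ge2}\frac{\dim G_q}{q(q-1)}.
$$
\end{prop}

\begin{proof}
We have $G_1\subset G_2\subset\cdots$. Put $b_q:=\dim G_q$. Let $V_q$ be the image of $V$ in $A/G_q$, and put $k_q:=\dim V_q$. Then $\dim V=b_1+k_1$.

The stabilizer of $qV_q$ is finite, and so is that of $jV_q$ for $j\le q$. Repeated use of Lemma \ref{kneser} gives $\dim qV_q=qk_q$. In particular, $k_q=0$ for $q>g$.

The image of $qV_q$ in $A/G_{q+1}$ is $qV_{q+1}$, of dimension at most $qk_{q+1}$. The fibers have dimension at most $b_{q+1}-b_q$. Therefore
$$
k_q-k_{q+1}\le\frac{b_{q+1}-b_q}{q}.
$$
Since $b_q$ is bounded, summation by parts gives
$$
\dim V\le b_1+\sum_{q\ge1}\frac{b_{q+1}-b_q}{q}=\sum_{q\ge2}\frac{b_q}{q(q-1)}.\qedhere
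$$
\end{proof}

\section{Jacobi forms}

In this section $\Lambda$ is a positive definite even lattice of rank $n$.

\subsection{Weights and orders of vanishing}

\begin{prop}\label{Jlow}
We have $k_{\min}(\Lambda)\ge-4\sigma(\Lambda)$.
\end{prop}

\begin{proof}
For $\tau\in\HH$, put $A_\tau:=(\Lambda\otimes\CC)/(\Lambda+\tau\Lambda)$, polarized by $(z,\bar w)/\mathrm{Im}\,\tau$. A primitive sublattice $\Lambda'$ defines an abelian subvariety with $\chi=\det\Lambda'$. If $\tau$ is not quadratic over $\QQ$, all abelian subvarieties arise in this way, and $\sigma(A_\tau)=\sigma(\Lambda)$.

Let $\phi\ne0$ be a weak Jacobi form of weight $k$. Let $\nu$ be the lowest degree occurring in its Taylor expansion in $z$. By the transformation law and the Fourier expansion, the coefficients in degree $\nu$ are holomorphic modular forms of weight $k+\nu$. Hence $k+\nu\ge0$.

Choose a non-quadratic $\tau$ at which one of these coefficients is not zero. The divisor of $\phi(\tau,\cdot)$ represents the polarization of $A_\tau$ and has multiplicity $\nu$ at $0$. By Proposition \ref{upper}, $-k\le\nu\le4\sigma(\Lambda)$.
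\end{proof}

\subsection{Forms of small weight}

For a Euclidean lattice $\Gamma$, let $I(\Gamma)$ be the mean of $\dist(x,\Gamma)^2$ over the torus $(\Gamma\otimes\RR)/\Gamma$. It is the mean of $|x|^2$ over the Voronoi cell. Let $I_0(\Lambda)$ be the mean of $\dist(x,\Lambda)^2$ over the finite group $\Lambda^*/\Lambda$.

The following result expresses that the determinant of the theta coefficients of a basis is a constant multiple of a power of the Dedekind function $\eta$.

\begin{thm}[Theorem B in \cite{LWZ}]\label{weights}
For even $n$, the weak Jacobi forms of index $\Lambda$ form a free $\CC[E_4,E_6]$-module of rank $\det\Lambda$. The mean of the weights of a homogeneous basis is $n/2-6I_0(\Lambda)$.
\end{thm}

For every $n$ it follows that
\begin{equation}\label{mean}
k_{\min}(\Lambda)\le\frac{n+5}{2}-6I_0(\Lambda).
\end{equation}
Indeed, for odd $n$ we apply the theorem to $\Lambda\oplus\ZZ(2)$. This gives a non-zero form of weight $k\le(n+1)/2-6I_0(\Lambda)$. In the last variable it is a theta function of degree $2$, so its first non-zero Taylor coefficient in that variable has order $\nu\le2$. This coefficient is a weak Jacobi form of index $\Lambda$ and weight $k+\nu$.

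\begin{prop}\label{moment}
If the inner products of a Euclidean lattice $\Gamma$ are rational, then
$$
\frac{1}{2\pi e}\,\sigma(\Gamma)\le I(\Gamma)\le\frac23\,\sigma(\Gamma).
$$
\end{prop}

\begin{proof}
For the upper bound we may rescale $\Gamma$ to be even. For a positive integer $t$, the number $I_0(\Gamma(t))/t$ is the mean of $\dist(x,\Gamma)^2$ over $t^{-1}\Gamma^*/\Gamma$. It tends to $I(\Gamma)$ as $t\to\infty$. By Proposition \ref{Jlow} and (\ref{mean}),
$$
6I_0(\Gamma(t))\le4t\sigma(\Gamma)+\frac{\mathrm{rank}\,\Gamma+5}{2}.
$$
We divide by $t$ and pass to the limit.

For the lower bound (cf. Dadush \cite{Dadush}), first let $\Gamma$ have rank $N$ and determinant $1$. The uniform distribution on its Voronoi cell has entropy $0$. Since the Gaussian maximizes entropy for a given second moment, $I(\Gamma)\ge N/(2\pi e)$.

In general we use the canonical filtration $\{\Gamma_i\}$, with its numbers $d_i$ and $d_0:=0$. As in (\ref{decomp}), we have
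$$
|x|^2=\sum_i(d_i-d_{i-1})|x|_i^2,
$$
where $|\cdot|_i$ is the pull-back of a Euclidean norm for which $\Gamma/\Gamma_{i-1}$ has determinant $1$. The minimum of this sum over a coset of $\Gamma$ is at least the sum of the minima. Averaging over the cosets gives
$$
I(\Gamma)\ge\sum_i(d_i-d_{i-1})\frac{\mathrm{rank}(\Gamma/\Gamma_{i-1})}{2\pi e}=\frac{\sigma(\Gamma)}{2\pi e}.\qedhere
$$
\end{proof}

\begin{rmk}
Up to the value of the constant, the upper bound in Proposition \ref{moment} is known. It follows from Regev--Stephens-Davidowitz \cite{RSD} together with the slicing theorem of Klartag--Lehec \cite{KL}; see also \cite{LRR}. Through the covering radius, those results also give Proposition \ref{Jlow} with some absolute constant. The proof above does not use them.
\end{rmk}

\begin{prop}\label{Jup}
We have $k_{\min}(\Lambda)\le-3\sigma(\Lambda)/(\pi e)+7n$.
\end{prop}

\begin{proof}
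Let $X$ be a shortest representative of a uniformly random class in $\Lambda^*/\Lambda$. Let $Y$ be independent of $X$ and uniform on the Voronoi cell of $\Lambda^*$. Then $X+Y$ is uniform modulo $\Lambda$, and $Y$ has mean zero. Hence
$$
I(\Lambda)\le I_0(\Lambda)+I(\Lambda^*).
$$
Every torsion free quotient of $\Lambda^*$ is dual to an integral lattice, so its determinant is at most $1$. Thus $\sigma(\Lambda^*)\le n$, and Proposition \ref{moment} gives
$$
I_0(\Lambda)\ge\frac{\sigma(\Lambda)}{2\pi e}-\frac{2n}{3}.
$$
We substitute this in (\ref{mean}) and use $(n+5)/2+4n\le7n$.
\end{proof}

\appendix
\section{Two numerical lemmas}

The first lemma is needed for Proposition \ref{key}, and the second for Proposition \ref{simple}.

Put $a:=\frac52-\log\frac52=1.583\ldots$. The function $ue^{a-u}$ decreases from $1$ to $0$ on $[\frac52,\infty)$. Let $u:(0,1]\to[\frac52,\infty)$ be its inverse function.

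\begin{lem}\label{A1}
Put $\Phi(y):=\sum_{q\ge2}\frac{\min(1,qy)}{q(q-1)}$ for $y\ge0$.
\begin{enumerate}
\item[(i)] If $0<x\le1$ and $x\le\Phi(y)$, then $y\ge x/u(x)$.
\item[(ii)] For every $g\ge1$, we have $\prod_{k=1}^gu(k/g)<4^g$.
\end{enumerate}
\end{lem}

\begin{proof}
We begin with (i). Put $\Psi(y):=y(a-\log y)$. This function is concave and strictly increasing on $(0,1]$. Let $\gamma=0.577\ldots$ be Euler's constant. For a positive integer $Q$,
$$
\Phi(1/Q)=\frac1Q\Big(1+\sum_{j=1}^{Q-1}\frac1j\Big)\le\frac{1+\gamma+\log Q}{Q}\le\Psi(1/Q).
$$
As $\Phi$ is affine on each interval $[\frac1{Q+1},\frac1Q]$, we get $\Phi\le\Psi$ on $(0,1]$.

The hypothesis of (i) forces $y>0$, and the conclusion is clear for $y>1$. For $y\le1$, we note that $x/u(x)=e^{a-u(x)}$, so
$$
\Psi(x/u(x))=x\le\Phi(y)\le\Psi(y).
$$
This proves (i).

For (ii), we use that $u$ is decreasing and integrate by parts:
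$$
\frac1g\sum_{k=1}^g\log u(k/g)\le\int_0^1\log u(x)\,dx=\log\frac52+\int_{5/2}^\infty e^{a-u}\,du=\log\frac52+\frac25.
$$
Finally, $\frac52e^{2/5}=3.729\ldots<4$.
\end{proof}

\begin{lem}\label{A2}
Let $0\le\ve_1\le\cdots\le\ve_g$ and $\ve_g>0$. Assume that $\ve_{i+j}\le\ve_i+\ve_j$ whenever $i+j\le g$. Then
$$
\ve_1\cdots\ve_g\ge g!\,(\ve_g/g)^g.
$$
\end{lem}

\begin{proof}
Put $\lambda:=\ve_g/g$ and $S_k:=\ve_1+\cdots+\ve_k$. Adding the inequalities $\ve_{k+1}\le\ve_j+\ve_{k+1-j}$ for $1\le j\le k$, we get
$$
k\ve_{k+1}\le2S_k\qquad(0\leq k<g).
$$
Hence $S_k/(k(k+1))$ is non-increasing for $1\le k\le g$. The case $k=g-1$ also gives $S_g\ge(g+1)\ve_g/2$. Therefore $S_k\ge\lambda k(k+1)/2$, that is,
$$
\sum_{j=1}^k(\ve_j-\lambda j)\ge0\qquad(1\le k\le g).
$$
In particular $\ve_1\geq\lambda>0$, and the numbers $1/\ve_j$ are positive and non-increasing. Summation by parts gives $\sum_{j=1}^g(\ve_j-\lambda j)/\ve_j\ge0$. So the arithmetic mean of the numbers $\lambda j/\ve_j$ is at most $1$, and hence so is their product.
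\end{proof}

\end{document}
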